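\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\detp}{\operatorname{det}'}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{kor}[thrm]{Corollary}
\numberwithin{equation}{section}

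\begin{document}
\title[Approximation of the $L^2$-torsion and its failure]
{The approximation of the $L^2$-torsion by coverings of hyperbolic manifolds
and its failure for trivial coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the analytic torsion of finite coverings of an odd-dimensional
hyperbolic orbifold of finite volume. For strongly acyclic coefficients we show
that Benjamini--Schramm convergence alone implies convergence to the
$L^2$-torsion, whatever the number and the shapes of the cusps. For trivial
coefficients we show that the limit formula is false, even for towers of normal
coverings of closed hyperbolic $3$-manifolds. Along these towers the torsion of
the first homology grows at an exponential rate which is an arbitrarily small
fraction of the conjectured one.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide which hypotheses are needed in the
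approximation theorem of M\"uller and Pfaff \cite{MP}. We begin with their
result.

Let $d=2n+1\ge3$, let $G=\SO^0(d,1)$ or $G=\Spin(d,1)$, and fix a lattice
$\Gamma_0\subset G$. Consider torsion-free subgroups $\Gamma\subset\Gamma_0$ of
finite index such that
\begin{equation}\label{neat}
\Gamma\cap P=\Gamma\cap N_P
\end{equation}
for every cuspidal parabolic subgroup $P$ with unipotent radical $N_P$. This is
the setting in which \cite{MP} defines the regularized analytic torsion
$T_X(\tau)$ of $X=\Gamma\backslash\HH^d$. Here $\tau$ is an irreducible
finite-dimensional representation of $G$, and the truncation of the cusps is
pulled back from $X_0=\Gamma_0\backslash\HH^d$. Let $t^{(2)}(\tau)$ be the
$L^2$-torsion per unit volume and let $\tau_\theta$ be the twist of $\tau$ by
the Cartan involution. For a sequence $\Gamma_i$ of such subgroups,
\cite[Theorem 1.1]{MP} gives
\begin{equation}\label{limit}
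\lim_{i\to\infty}\frac{\log T_{X_i}(\tau)}{\vol(X_i)}=t^{(2)}(\tau)
\end{equation}
under four hypotheses:
\begin{enumerate}
\item[(a)] the length $\ell(\Gamma_i)$ of the shortest closed geodesic tends to
infinity;
\item[(b)] the shapes of the cusp tori stay in a compact set (cusp uniformity);
\item[(c)] the sum of $1+\log[\Gamma_0\cap N_P:\Gamma_i\cap N_P]$ over the cusps
of $X_i$ is $o([\Gamma_0:\Gamma_i])$;
\item[(d)] $\tau\not\cong\tau_\theta$.
\end{enumerate}

The cocompact case is due to Bergeron and Venkatesh \cite{BV}. In that case (a)
was relaxed to Benjamini--Schramm convergence in \cite[Theorem 8.4]{ABB}.
Raimbault \cite{Ra1} treats Benjamini--Schramm convergent sequences of cusped
$3$-manifolds under a weakened form of (b), and leaves open whether such a
condition is necessary. Congruence subgroups of other arithmetic groups are
studied in \cite{MM} and \cite{Be}.

Our first theorem removes (b) and (c) and weakens (a). For $\gamma\in\Gamma_0$
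let $c_\Gamma(\gamma)$ be the number of fixed points of $\gamma$ in
$\Gamma_0/\Gamma$. For coverings, Benjamini--Schramm convergence to $\HH^d$ is
the condition
\begin{equation}\label{BS}
\lim_{i\to\infty}\frac{c_{\Gamma_i}(\gamma)}{[\Gamma_0:\Gamma_i]}=0
\quad\text{for all }\gamma\in\Gamma_0-\{1\}.
\end{equation}

\begin{thrm}\label{thmA}
Let $\Gamma_i\subset\Gamma_0$ be torsion-free subgroups of finite index which
satisfy \eqref{neat} and \eqref{BS}. Then \eqref{limit} holds for every
$\tau\not\cong\tau_\theta$.
\end{thrm}

By a \emph{normal tower} we mean a decreasing sequence of normal subgroups of
finite index with trivial intersection.

\begin{kor}\label{korA}
Hypotheses \textup{(a)} and \textup{(d)} alone imply \eqref{limit}. If
\textup{(d)} holds, then \eqref{limit} holds for every normal tower of
torsion-free subgroups satisfying \eqref{neat}.
\end{kor}

This leaves (d), which provides a spectral gap. It has been expected to be
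superfluous for coverings; see \cite[Conjecture 8.2]{Lu3},
\cite[Conjecture 8.2]{ABB} and the conjecture on coverings in
\cite[Section 1]{BD}. The basic case is $d=3$ and $\tau=1$, where
$t^{(2)}(1)=-1/(6\pi)$. In this case L\"uck's conjecture
\cite[Conjecture 1.12(2)]{Lu2} on aspherical manifolds predicts moreover that
$\log|H_1(X_i;\Z)_{\tors}|/\vol(X_i)$ tends to $1/(6\pi)$ along every normal
tower. L\^e \cite{Le} proved that the upper limit is at most $1/(6\pi)$. Our main
result disproves all of these conjectures.

\begin{thrm}\label{thmB}
For every $\epsilon>0$ there exist a closed oriented hyperbolic $3$-manifold
$X_0=\Gamma_0\backslash\HH^3$ and a normal tower $\Gamma_i$ in $\Gamma_0$ such
that
\[
\limsup_{i\to\infty}\frac{|\log T_{X_i}(1)|}{\vol(X_i)}\le\epsilon
\quad\text{and}\quad
\limsup_{i\to\infty}\frac{\log|H_1(X_i;\Z)_{\tors}|}{\vol(X_i)}\le\epsilon .
\]
\end{thrm}

These towers satisfy (a), (b) and (c), so (d) cannot be omitted from the theorem
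of M\"uller and Pfaff. The manifold $X_0$ depends on $\epsilon$. We prove nothing
about non-trivial $\tau\cong\tau_\theta$, about $\tau=1$ for $d\ge5$, or about the
conjecture of \cite{BV}, which concerns congruence subgroups.

Three earlier results are close to Theorem \ref{thmB}. Brock and Dunfield
\cite{BD} found Benjamini--Schramm convergent closed $3$-manifolds which violate
\eqref{limit}, but these are not coverings of a fixed manifold. Guo \cite{Gu}
constructed cofinal towers of link complements, which have no homology torsion.
They are non-compact and are not asserted to be normal over the base. Kammeyer
\cite{Ka}, building on work of Boschheidgen, disproved the approximation of
Fuglede--Kadison determinants over the Heisenberg group. He points out that his
example leaves the conjecture for aspherical manifolds open.

We now describe the method. Theorem \ref{thmA} follows from the trace formula
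estimates of \cite{MP} once the constant term of an Epstein zeta function is
bounded in terms of the shortest vector of the lattice instead of its shape.

A model for Theorem \ref{thmB} is the element $1-2t(1-x)$ of the group ring of
$\langle x\rangle\wr\langle t\rangle=\Z\wr\Z$. In a representation of
$\Z/q\wr\Z/m$ induced from a character $(\zeta_j)$ of $(\Z/q)^m$, its determinant
is $1-2^m\prod_j(1-\zeta_j)$. If $m$ is much larger than $q$, then for most
characters some $\zeta_j$ equals $1$, and the determinant does not see the
factor $2$. Nilpotence of this kind is also the mechanism in \cite{Ka}, and the
splitting of operators over lamplighter groups into finite segments is familiar
from \cite{DS}.

We realize the model by a circular chain $N$ of $3$-manifolds with totally
geodesic boundary. The reflections in the boundary play the part of $x$. The part
of the factor $2$ is played by a surface diffeomorphism $\psi$ which closes the
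chain and makes $\vol(N)$ large. We construct finite quotients of the reflection
group such that, in most irreducible representations, one link of the chain is
acyclic and each subsequent link is acyclic relative to the earlier ones. The
torsion is then a product over the links and is bounded independently of $\psi$.
The main difficulty is to obtain exact acyclicity in arbitrarily deep quotients.
For this we combine Agol's fibering theorem, used as in \cite{FK} and \cite{FV},
with reduction modulo a large prime.

Section \ref{secprel} collects the results of \cite{MP} that we use and some
facts about combinatorial torsion. In section \ref{secgeom} we estimate the
geometric side of the trace formula. The manifold $N$ is built in section
\ref{secN}, the acyclicity of its pieces is proved in section \ref{secacyc}, and
the tower is constructed in section \ref{sectower}. The theorems are proved in
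section \ref{secproof}.

\section{Preliminaries}\label{secprel}

\subsection{The regularized trace}
Let $\tau\not\cong\tau_\theta$ and let $X=\Gamma\backslash\HH^d$ be as in the
introduction. Fix representatives $P_l$ of the cusps of $\Gamma_0$. The cusps of
$X$ above $P_l$ correspond to the orbits $\mathfrak o$ of $\Gamma_0\cap P_l$ in
$\Gamma_0/\Gamma$. By \eqref{neat}, the stabilizer of a point of $\mathfrak o$ is
$\exp\Lambda_{\mathfrak o}$, where $\Lambda_{\mathfrak o}$ is a sublattice of
$\log(\Gamma_0\cap N_{P_l})\subset\R^{2n}$. Up to isometry it depends only on
$\mathfrak o$. For a lattice $\Lambda\subset\R^{2n}$ let $C(\Lambda)$ be the
constant term at $s=0$ of
$\zeta_\Lambda(s)=\sum_{v\in\Lambda-\{0\}}\|v\|^{-2n(1+s)}$. Let $\kappa(X)$ be
the number of cusps and put
\[
\alpha(X):=\vol(S^{2n-1})^{-1}\sum_{\mathfrak o}
C(\Lambda_{\mathfrak o})\vol(\Lambda_{\mathfrak o}).
\]
Let $\Delta_k$ be the Laplacian on $k$-forms on $X$ twisted by $\tau$, and let
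$h^k_t\in C^\infty(G)$ be the trace of the corresponding heat kernel on $\HH^d$.
For a loxodromic $\gamma\in\Gamma_0$ with centralizer $\Gamma_{0,\gamma}$ put
$O_\gamma(h)=\int_{\Gamma_{0,\gamma}\backslash G}h(g^{-1}\gamma g)\,dg$. Finally
let
\[
K_X(t):=\frac12\sum_k(-1)^kk\Tr_{\reg}(e^{-t\Delta_k}),\qquad
\cM_{t_0}(u):=\frac{d}{ds}\Big(\frac1{\Gamma(s)}\int_0^{t_0}u(t)t^{s-1}dt\Big)
\Big|_{s=0},
\]
so that
\begin{equation}\label{split}
\log T_X(\tau)=\cM_{t_0}(K_X)+\int_{t_0}^\infty K_X(t)\,\frac{dt}t .
\end{equation}

\begin{prop}[{\cite[Proposition 7.2 and Sections 8, 9]{MP}}]\label{propMP}
The following hold with constants $C,c>0$ independent of $X$.
\begin{enumerate}
\item There are functions $a_k,b_k$ independent of $X$ such that
\[
\Tr_{\reg}(e^{-t\Delta_k})=\vol(X)h^k_t(1)+\sum_{[\gamma]}c_\Gamma(\gamma)
O_\gamma(h^k_t)+\kappa(X)a_k(t)+\alpha(X)b_k(t),
\]
where $[\gamma]$ runs over the loxodromic conjugacy classes of $\Gamma_0$.
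The functional $\cM_{t_0}$ is defined on each of the four resulting parts of
$K_X$. On the first it equals $\vol(X)(t^{(2)}(\tau)+O(e^{-ct_0}))$.
\item For $t\ge10$ one has
$|\Tr_{\reg}(e^{-t\Delta_k})|\le
Ce^{-ct}\bigl(|\Tr_{\reg}(e^{-\Delta_k})|+\vol(X)\bigr)$.
\item For $t\le t_0$ one has
$|h^k_t(g)|\le C(t_0)t^{-d/2}e^{-\operatorname{dist}(o,go)^2/4t}$, where $o$ is
the base point of $\HH^d$.
\end{enumerate}
\end{prop}

\subsection{Combinatorial torsion}
For a finite complex $C_*$ of finite-dimensional Hilbert spaces put
\[
\rho(C_*):=\sum_k(-1)^k\log\detp\partial_k ,
\]
where $\detp$ is the product of the non-zero singular values. This is additive
in orthogonal sums. It is also additive in short exact sequences of acyclic
complexes, if the subcomplex and the quotient carry the induced norms. Cellular
chain complexes are normed so that the cells are orthonormal, and
$\rho(X):=\rho(C_*(X;\C))$.

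Let $\cK$ be a finite group and $\Theta$ a set of irreducible representations of
$\cK$. Its Plancherel measure is
$\mu(\Theta)=|\cK|^{-1}\sum_{\sigma\in\Theta}(\dim\sigma)^2$. We write
$C_*^\Theta$ for the sum of the corresponding isotypical components.

\begin{lem}\label{lemint}
Let $\cK$ act simplicially on a finite simplicial pair with at most $m$ orbits of
simplices. Let $C_*$ be the complex of relative chains over $\C$ and assume that
$\|\partial_k\|\le b$ for all $k$, where $b\ge1$. If $\Theta$ is Galois stable,
then
\[
|\rho(C_*^\Theta)|\le m\,|\cK|\,\mu(\Theta)\log b .
\]
\end{lem}
\begin{proof}
The subspace $C_k^\Theta$ is defined over $\Q$ and is invariant under the integral
matrix $\partial_k^*\partial_k$. So the characteristic polynomial of the
restriction is integral, and
$1\le\detp(\partial_k|C_k^\Theta)\le b^{\dim C_k^\Theta}$. Each orbit spans a
subrepresentation of the regular representation. Hence
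$\sum_k\dim C_k^\Theta\le m|\cK|\mu(\Theta)$.
\end{proof}

The next lemma is essentially known; compare \cite{Lu3} and \cite{Le}.

\begin{lem}\label{lemtower}
Let $X_i$ be the coverings given by a normal tower over a closed oriented
hyperbolic $3$-manifold, with the lifts of a fixed smooth triangulation. Then
\begin{enumerate}
\item $\log T_{X_i}(1)=-\rho(X_i)+o(\vol X_i)$,
\item $\log|H_1(X_i;\Z)_{\tors}|\le\rho(X_i)+o(\vol X_i)$,
\item $\limsup_i\rho(X_i)/\vol(X_i)\le 1/(6\pi)$.
\end{enumerate}
\end{lem}
\begin{proof}
The $L^2$-Betti numbers of the base vanish. So L\"uck's approximation theorem
\cite[Chapter 13]{Lu1} shows that all Betti numbers of $X_i$ are $o(\vol X_i)$.

(1) By the Cheeger--M\"uller theorem, $T_{X_i}(1)$ is the Reidemeister torsion
formed with the $L^2$-norm on cohomology. The number $e^{-\rho(X_i)}$ is the one
formed with the combinatorial norm. The Whitney map is bounded uniformly in $i$,
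and by interior elliptic estimates so is the de Rham map on harmonic forms. Thus
the two norms are uniformly equivalent, and the difference in (1) is
$O(\sum_kb_k(X_i))$.

(2) Let $R_k$ be the covolume of the image of $H_k(X_i;\Z)$ in $H_k(X_i;\R)$ for
the combinatorial norm, and let $f_k$ be the number of $k$-simplices. The number
$\detp\partial_k$ is the product of $|H_{k-1}(X_i;\Z)_{\tors}|$ and the covolumes
of the integral points in the kernel and in the real image of $\partial_k$. Hence
\[
e^{\rho(X_i)}=|H_1(X_i;\Z)_{\tors}|\,R_2R_1^{-1}(f_0f_3)^{-1/2}.
\]
Choose $b_1$ fundamental cycles of a spanning tree which form a basis of
$H_1(X_i;\Q)$. Their Gram determinant is at least $R_1^2$. The matrix of
fundamental cycles is totally unimodular, so the Cauchy--Binet formula gives
$R_1^2\le\binom{f_1}{b_1}=e^{o(\vol X_i)}$. The number $R_2^{-1}$ is the covolume
of the image of $H^2(X_i;\Z)$. The same argument in the dual graph bounds it by
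$e^{o(\vol X_i)}$.

(3) The numbers $(\detp\partial_1)^2/f_0$ and $(\detp\partial_3)^2/f_3$ count the
spanning trees of the $1$-skeleton and of the dual graph. By \cite{Ly1} and
\cite{Ly2}, the normalized logarithms of $\detp\partial_1$ and $\detp\partial_3$
therefore converge to those of the Fuglede--Kadison determinants. For
$\partial_2$ the spectral measures converge weakly, and their masses at $0$
converge by L\"uck's theorem. So the upper limit of the normalized
$\log\detp\partial_2$ is at most the logarithm of the Fuglede--Kadison
determinant. The claim follows because the combinatorial $L^2$-torsion of the base
is $-\vol/(6\pi)$ \cite[Chapter 3]{Lu1}.
\end{proof}

\section{Estimates for the geometric side of the trace formula}\label{secgeom}

We first bound $C(\Lambda)$ uniformly over all shapes of $\Lambda$.

\begin{lem}\label{lemEp}
If the shortest non-zero vector of $\Lambda\subset\R^{2n}$ has length $\lambda$,
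then
\[
|C(\Lambda)|+\vol(\Lambda)^{-1}\le C_n\,g(\lambda),\qquad
g(\lambda):=\lambda^{-2n}(1+|\log\lambda|).
\]
\end{lem}
\begin{proof}
Put $m=2n$ and assume first that $\lambda=1$. Take a Minkowski reduced basis with
$1=\|v_1\|\le\dots\le\|v_m\|$. Then $\vol(\Lambda)\asymp\prod\|v_j\|$ and
$\|\sum x_jv_j\|\gg\max_j|x_j|\,\|v_j\|$. Let $\mathcal N(R)$ be the number of
non-zero lattice points of norm at most $R$, and let $\omega_m$ be the volume of
the unit ball. We claim that
\[
\mathcal N(R)=\omega_mR^m/\vol(\Lambda)+O(R^{m-1}),\qquad R\ge1 .
\]
For $R\ge\|v_m\|$, tiling by fundamental parallelepipeds gives the error
$O(1+R^{m-1}\|v_m\|/\vol(\Lambda))$, which is $O(R^{m-1})$. For $R\le\|v_m\|$ the
points counted have $x_m=O(1)$ and all $x_j=O(R)$, so both $\mathcal N(R)$ and
the main term are $O(R^{m-1})$. This proves the claim. Inserting it into
\[
\zeta_\Lambda(s)=m(1+s)\int_1^\infty\mathcal N(R)R^{-m(1+s)-1}dR
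\]
shows that the residue and the constant term at $0$ are $O(1)$. The general case
follows from $\zeta_{\lambda\Lambda}(s)=\lambda^{-m(1+s)}\zeta_\Lambda(s)$.
\end{proof}

\begin{prop}\label{propcusp}
If \eqref{BS} holds, then $\kappa(X_i)+|\alpha(X_i)|=o([\Gamma_0:\Gamma_i])$.
\end{prop}
\begin{proof}
Consider the cusps above one $P_l$. The number $\vol(\Lambda_{\mathfrak o})$ is a
fixed multiple of $|\mathfrak o|$. The minimal length $\lambda_{\mathfrak o}$ in
$\Lambda_{\mathfrak o}$ is bounded below in terms of $\Gamma_0$, so
$g(\lambda_{\mathfrak o})$ is bounded. If $\lambda_{\mathfrak o}\le R$, then every
point of $\mathfrak o$ is fixed by an element of the finite set
$U_R=\{\eta\in\Gamma_0\cap N_{P_l}:0<\|\log\eta\|\le R\}$. By Lemma \ref{lemEp}
the contribution of these cusps to $\kappa(X_i)+|\alpha(X_i)|$ is at most
\[
C\sum_{\mathfrak o}|\mathfrak o|\,g(\lambda_{\mathfrak o})\le
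C'\sum_{\eta\in U_R}c_{\Gamma_i}(\eta)+
C[\Gamma_0:\Gamma_i]\sup_{\lambda>R}g(\lambda).
\]
Divide by the index, let $i\to\infty$, and then let $R\to\infty$.
\end{proof}

Let $\ell(\gamma)$ be the translation length of a loxodromic
$\gamma\in\Gamma_0$, and let $\ell_0>0$ be the least of these lengths.

\begin{lem}\label{lemhyp}
For $t\le t_0$ one has
$|O_\gamma(h^k_t)|\le C(t_0)\,\ell(\gamma)\,e^{-\ell(\gamma)^2/16t_0}\,
e^{-\ell_0^2/16t}$.
\end{lem}
\begin{proof}
A point at distance $r$ from the axis of $\gamma$ is moved by a distance $D$ with
$\sinh(D/2)\ge\cosh r\,\sinh(\ell(\gamma)/2)$. Hence $D\ge\ell(\gamma)$ and
$D\ge2r-C$, with $C$ depending only on $\ell_0$. Moreover
\[
\frac{D^2}{4t}\ge\frac{D^2}{16t_0}+\frac{\ell(\gamma)^2}{16t_0}
+\frac{\ell_0^2}{8t}.
\]
Now integrate the bound of Proposition \ref{propMP}(3) over
$\langle\gamma\rangle\backslash\HH^d$. The radial volume density is at most
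$C\ell(\gamma)e^{2nr}$, and $t^{-d/2}e^{-\ell_0^2/16t}$ is bounded.
\end{proof}

\section{A family of manifolds with totally geodesic boundary}\label{secN}

From here to the end of section \ref{sectower} the dimension is three and the
notation of section \ref{secgeom} is not used. A compact orientable $3$-manifold
is \emph{simple} if it is irreducible and boundary irreducible, and every properly
embedded incompressible annulus or torus is boundary parallel. Gluing simple
manifolds along boundary components of genus two gives a simple manifold. We
write $\chi_-$ for Thurston's complexity of a surface.

\begin{lem}\label{lemZ}
For every $r\ge2$ there is a simple manifold $Z$ with $2r$ boundary components,
all of genus two, such that the union of any $r$ of them minimizes $\chi_-$ in its
class in $H_2(Z;\Z)$.
\end{lem}
\begin{proof}
Take a link in $S^3$ whose components are grouped into $2r$ pairs. We require that
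for every set of $r$ pairs, the $2r\times2r$ matrix of linking numbers with the
other $r$ pairs is non-singular. This is possible because linking numbers can be
prescribed arbitrarily and each determinant is a non-zero polynomial in them. In
the link exterior, join the two tori of each pair by an arc. By
\cite[Theorem 1.1]{My}, a system of proper arcs in a compact connected orientable
$3$-manifold without boundary spheres is homotopic, relative to its end points, to
one with simple exterior. Let $Z$ be this exterior. It is the complement of $2r$
handlebodies of genus two in $S^3$.

The group $H_2(Z;\Z)$ is generated by the boundary components $A_j$, with the one
relation $\sum[A_j]=0$. Let $I$ be a set of $r$ indices. Define a linear form
$\xi$ by $\xi[A_j]=1$ for $j\in I$ and $\xi[A_j]=-1$ otherwise. A connected closed
surface $S\subset Z$ separates $S^3$. One side $U$ contains a set $J$ of at most
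$r$ of the handlebodies, and $[S]=\pm\sum_{j\in J}[A_j]$. The linking matrix
between $J$ and its complement has rank $2|J|$, and it factors through
$H_1(U;\Q)$, whose dimension is the genus of $S$. So the genus is at least $2|J|$,
and $\chi_-(S)\ge2|J|\ge2|\xi[S]|$. Summing over components, every surface in the
class $\sum_{j\in I}[A_j]$ has $\chi_-\ge2r$.
\end{proof}

Fix $\nu\ge2$ and put
\[
E:=(\Z/2)^\nu,\qquad L:=(\Z/2)^2,\qquad r:=3\cdot2^{\nu-1}.
\]
Let $\chi_a$, $1\le a<2^\nu$, be the non-trivial characters of $E$. For each $a$
take two copies $Z_a$ and $Z_a'$ of $Z$. Glue $r-1$ boundary components of $Z_a$
to $r-1$ boundary components of $Z'_a$. We call the result $Y_a$ and the glued
surfaces \emph{inner}. One further boundary component of $Z_a$ is the
\emph{entrance} of $Y_a$, and one of $Z_a'$ is its \emph{exit}. The remaining $r$
boundary components of each copy are \emph{mirrors}. We label them bijectively by
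the pairs
\[
(v,c)\in E\times(L-\{0\}),\qquad
\chi_a(v)=1\text{ on }Z_a,\qquad\chi_a(v)=-1\text{ on }Z_a'.
\]
Gluing the exit of each $Y_a$ to the entrance of $Y_{a+1}$ gives a chain $Y$. Fix
a smooth triangulation of $Y$ in which all $Z_a$, $Z_a'$ and the union of the
mirrors are full subcomplexes.

Let $\Sigma$ be the last exit. Attach a \emph{collar} $\Sigma\times[0,1]$ along
$\Sigma\times\{0\}$, and glue $\Sigma\times\{1\}$ to the first entrance by a
diffeomorphism $\psi$. All gluings are chosen so that the resulting manifold
$N=N_\psi$ is oriented. It is simple and its boundary is the union of the mirrors.
By Thurston's hyperbolization theorem it has a hyperbolic metric with totally
geodesic boundary. Its double $DN$ is a closed hyperbolic manifold. We extend the
triangulation of $Y$ over the collar.

The next lemma uses surgery on level curves, as in \cite{BD}.

\begin{lem}\label{lemvol}
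For fixed $Y$, the volume of $N_\psi$ is unbounded as $\psi$ varies.
\end{lem}
\begin{proof}
Fix one $\psi$ and two simple closed curves which fill $\Sigma$. Let
$c_1,\dots,c_u$ be these two curves taken alternately, and place them on
successive levels of the collar. With their mirror images they form a link of $2u$
components in $DN$. Let $Q$ be its exterior, and cut $Q$ along the parts of these
$2u$ levels which lie in $Q$. The pieces are products $\Sigma\times[0,1]$ and the
double of $Y$ along the mirrors, which is simple. The cutting surfaces are
incompressible, so $Q$ is irreducible.

Let $T$ be an incompressible torus in $Q$ which meets the cutting surfaces
minimally. No piece contains such a torus, so $T$ is cut into incompressible
annuli. An annulus joining the two ends of a product would give an essential curve
which can be made disjoint from each of $c_j$ and $c_{j+1}$, and there is none. So
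every annulus is parallel to an annulus in one level. By minimality that annulus
contains the link component on this level. Hence $T$ meets only one level, and it
consists of nested annuli passing over and under one link component. The two
innermost annuli have the same boundary, so they form $T$, and $T$ is boundary
parallel.

The manifold $Q$ contains a closed incompressible surface of genus two, so it is
not Seifert fibred. Thus it is hyperbolic, and its volume is at least a constant
times its number $2u$ of cusps \cite{Ad}. Perform $1/k$-surgery on each $c_j$ with
respect to the surface framing, and the mirror image surgery in the other half.
The result is $DN_{\psi'}$, where $\psi'$ differs from $\psi$ by Dehn twists. By
Thurston's Dehn surgery theorem its volume tends to $\vol(Q)$ as $k\to\infty$.
\end{proof}

A \emph{pattern} is a pair $(\chi,\eta)$, where $\chi$ is a non-trivial character
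of $E$ and $\eta$ is any character of $L$. It gives the mirror with label $(v,c)$
the sign $\chi(v)\eta(c)$. Let $F_a^+$ and $F_a^-$ be the unions of the positive
and of the negative mirrors of $Y_a$. Let $\cS\subset DN$ be the union of the
boundaries of all copies of $Z$.

\begin{lem}\label{lemtaut}
For every pattern there is a coorientation of $\cS$ with the following
properties.
\begin{enumerate}
\item It points into $Y_a$ along the entrance and $F_a^-$, and out of $Y_a$ along
the exit and $F_a^+$.
\item For the pattern $(\chi_a,1)$, it points into $Z_a$ along all inner surfaces
of $Y_a$.
\item Every union of components of $\cS$ is norm minimizing in $DN$, and so is its
preimage in any finite covering.
\end{enumerate}
\end{lem}
\begin{proof}
Let $k$ and $k'$ be the numbers of negative mirrors of $Z_a$ and $Z_a'$. If
$\chi\ne\chi_a$, then $\chi$ takes both values equally often on each coset of
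$\ker\chi_a$. A non-trivial $\eta$ is negative on two of the three elements of
$L-\{0\}$. Therefore
\[
(k,k')=\begin{cases}(r/2,r/2),&\chi\ne\chi_a,\\
(0,r),&\chi=\chi_a,\ \eta=1,\\
(2r/3,r/3),&\chi=\chi_a,\ \eta\ne1.\end{cases}
\]
In all cases $k+k'=r$ and $k\le r-1$. Coorient the entrances, exits and mirrors
according to (1). Let $k$ inner surfaces point into $Z_a'$ and the other $r-1-k$
into $Z_a$. Then (2) holds, and each of $Z_a$, $Z_a'$ has exactly $r$ inward
boundary components. On the second half of $DN$ take the opposite of the reflected
coorientation. The two choices agree along $\partial N$.

By Lemma \ref{lemZ}, each copy of $Z$ is now a taut sutured manifold without
sutures. The two collars are products. By \cite[Section 5]{Ga} all pieces carry
cooriented foliations without Reeb components which are tangent to the boundary.
They fit together to such a foliation of $DN$ in which $\cS$ is a union of leaves.
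By Thurston's theorem on compact leaves (see \cite[Section 2]{Ga}), $\cS$ is norm
minimizing. By the triangle inequality so is every union of its components.
Finally, the Thurston norm is multiplicative under finite coverings
\cite[Corollary 6.13]{Ga}.
\end{proof}

\section{Acyclicity for generic characters}\label{secacyc}

\begin{lem}\label{lemalex}
Let $M$ be a closed oriented hyperbolic $3$-manifold with $b_1(M)\ge2$. Put
$\Xi=H_1(M;\Z)/\mathrm{torsion}$ and let $\mathbb K$ be the field of fractions of
$\Z[\Xi]$. Let $S\subset M$ be a cooriented norm minimizing surface whose dual
class $\phi$ lies in the closure of a fibred cone. Assume that each component of
$S$ has genus at least two and that its fundamental group has non-zero image in
$\Xi$. Let $W$ be $M$ cut along $S$, and let $S_\pm\subset\partial W$ be the two
copies of $S$. Then $H_*(W,S_\pm;\mathbb K)=0$.
\end{lem}
\begin{proof}
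Put $g=\chi_-(S)$ and let $P\in\Z[\Xi]$ be the Alexander polynomial of $M$. The
Alexander norm equals the Thurston norm on fibred classes
\cite[Theorem 1.1]{Mc}, hence by continuity on $\phi$. So $P\ne0$, and the image
of $P$ under $\xi\mapsto\xi t^{\phi(\xi)}$ is an element of
$\mathbb K[t^{\pm1}]$ whose highest and lowest degrees differ by $g$. Since
$b_1(M)\ge2$, the polynomial $P$ is the Milnor torsion of $M$
\cite[Section 14]{Tu}. Thus the homology of $M$ with coefficients in
$\mathbb K[t^{\pm1}]$ is torsion, and the alternating product of its orders is
this Laurent polynomial, up to a unit.

The local system $\mathbb K$ is non-trivial on every component of $S$, and hence
on every component of $W$. So $H_*(S;\mathbb K)$ is concentrated in degree one and
has dimension $g$, and $H_0(W;\mathbb K)=H_3(W;\mathbb K)=0$. Consider the
Mayer--Vietoris sequence
\[
\cdots\to H_k(S;\mathbb K)[t^{\pm1}]\xrightarrow{\,i_--ti_+\,}
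H_k(W;\mathbb K)[t^{\pm1}]\to H_k(M;\mathbb K[t^{\pm1}])\to\cdots.
\]
It shows that $H_2(W;\mathbb K)=0$, that $\dim H_1(W;\mathbb K)=g$, and that the
homology of $M$ is concentrated in degree one, where its order is
$\det(i_--ti_+)$. The highest and lowest degrees of this $g\times g$ determinant
can differ by $g$ only if both $i_-$ and $i_+$ are invertible.
\end{proof}

Put $\pi=\pi_1(N)$. The universal covering $\widetilde N$ is a convex subset of
$\HH^3$ bounded by a set $\cH$ of disjoint planes. Let $s_H$ be the reflection in
$H\in\cH$. By Poincar\'e's polyhedron theorem these reflections generate the free
product $R$ of the groups $\langle s_H\rangle$, and
\[
\Gamma^*:=R\rtimes\pi
\]
is a discrete group of isometries with quotient space $N$. Its elements of finite
order other than $1$ are reflections. Its orientation preserving subgroup is
$\pi_1(DN)$.

We call the following pairs \emph{basic}:
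\begin{itemize}
\item $(Y_a,\text{entrance}\cup F_a^-)$ and $(Y_a,\text{exit}\cup F_a^+)$, for
every $a$ and every pattern;
\item $Z_a$ or $Z_a'$, relative to the union of its mirrors or to the union of its
other boundary components.
\end{itemize}

\begin{prop}\label{propgen}
There is a normal subgroup $\Delta\subset\Gamma^*$ of finite index, contained in
$\pi_1(DN)$, with the following properties.
\begin{enumerate}
\item $\Delta$ is residually a finite $p$-group for every prime $p$.
\item Let $\Xi=H_1(\Delta;\Z)/\mathrm{torsion}$. There is a non-zero
$f\in\Z[\Xi]$ such that the preimage in $\Delta\backslash\HH^3$ of every basic
pair has a contractible chain complex with coefficients in $\Z[\Xi][1/f]$.
\end{enumerate}
\end{prop}
\begin{proof}
By \cite{Ag2} and \cite{HW}, a subgroup of finite index of $\pi_1(DN)$ embeds in a
right-angled Artin group. Such groups are residually torsion-free nilpotent
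\cite{DK}, hence residually $p$ for all $p$, and they are virtually RFRS
\cite{Ag1}. For a closed irreducible manifold with RFRS fundamental group, every
non-zero integral cohomology class of degree one lies in the closure of a fibred
cone after pull-back to some finite covering \cite[Theorem 5.1]{Ag1}. By the
definition of RFRS, every non-trivial element has infinite order in the
abelianization of some subgroup of finite index which contains it.

Both conclusions persist in further finite coverings, the second for a power of
the element. We apply the first to the finitely many surfaces of Lemma
\ref{lemtaut}(3), and the second to one element from each component of $\cS$.
Let $\Delta$ be the normal core in $\Gamma^*$ of the intersection of all the
subgroups obtained. We have $b_1(DN)\ge2$, since $N$ has at least three boundary
components. Thus Lemma \ref{lemalex} applies in $\Delta\backslash\HH^3$ to the
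preimage of each of these surfaces.

Take first the union of all mirrors, entrances and exits, with the coorientation
of any pattern. This shows that the basic pairs of the first kind are acyclic over
$\mathbb K$. Take next all of $\cS$ with the pattern $(\chi_a,1)$. By Lemma
\ref{lemtaut}(1) and (2), the mirrors are exactly the outward boundary of $Z_a$
and the inward boundary of $Z'_a$. This gives the pairs of the second kind. Let
$f$ be a common denominator of chain contractions of these finitely many
complexes.
\end{proof}

\section{The tower of coverings}\label{sectower}

Fix $\delta>0$. Choose a prime $q$ and put $A=\Xi/q\Xi$. The proportion of
characters $z$ of $A$ with $z(f)=0$ is $O(1/q)$, and we take $q$ so large that it
is at most $\delta$. Then choose an odd prime $p$ which does not divide the norm
of any non-zero $z(f)\in\Z[e^{2\pi i/q}]$. Let
$\Delta^{(1)}\supset\Delta^{(2)}\supset\cdots$ be the lower $p$-central series of
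$\Delta$. Its terms are normal in $\Gamma^*$, have $p$-power index in $\Delta$,
and have trivial intersection.

Let $\phi\colon\pi\to\Z$ be dual to $\Sigma$. The corresponding infinite cyclic
covering of $N$ is a chain of copies of $Y$, each followed by a collar. We number
these by $\Z$ and call the number the \emph{level}. Each $H\in\cH$ then has a
level, with $\lev(\gamma H)=\lev(H)+\phi(\gamma)$, and a $\pi$-invariant label
$(v(H),c(H))$.

\subsection{The finite quotients}
For $k\ge1$ let $\Omega_k$ be the finite set
$(\pi\cap\Delta^{(k)})\backslash\cH$. Let $W_k$ be the free product of groups of
order two with generators $[H]\in\Omega_k$. The homomorphism $W_k\to L$,
$[H]\mapsto c(H)$, is injective on each free factor. So its kernel is a finitely
generated free group. Choose a term $U_k$ of the lower $p$-central series of this
kernel which contains no non-trivial element of word length at most $k$ in $W_k$,
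and put
\[
B_k:=W_k/U_k .
\]
This finite group has a normal $p$-subgroup with quotient $L$. The group $\pi$
acts on it through its action on $\Omega_k$.

Put $m_0=1$. Choose inductively powers $m_k$ of $p$, with $m_k>(2k+1)m_{k-1}$, so
large that
\begin{equation}\label{mk}
\bigl(1-|B_k|^{-(2k+1)}\bigr)^{\lfloor m_k/((2k+1)m_{k-1})\rfloor}\le2^{-k}\delta .
\end{equation}
For $j\in\Z/m_k$ define $f_{k,j}\colon R\to B_k$ by
\[
f_{k,j}(s_H):=\begin{cases}[H],&\lev(H)-j\in\{-k,\dots,k\}\bmod m_k,\\
1,&\text{otherwise.}\end{cases}
\]
Then $f_{k,j+\phi(\gamma)}(\gamma x\gamma^{-1})=\gamma\cdot f_{k,j}(x)$ for
$\gamma\in\pi$ and $x\in R$. For $i\ge1$ put
\[
\cL_i:=\prod_{k\le i}B_k^{\Z/m_k},\qquad
\cG_i:=E\times\{\pm1\}\times\cL_i,\qquad\cK_i:=\cG_i\times A,
\]
and define $F_i\colon R\to\cG_i$ by $F_i(s_H)=(v(H),-1,(f_{k,j}(s_H))_{k,j})$.
This map is $\pi$-equivariant, where $\pi$ acts on $\cL_i$ through its action on
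the $B_k$ and by shifting $j$. Put
\[
\Pi:=\pi\cap\Delta,\qquad\Pi_i:=\pi\cap\Delta^{(i)}\cap\phi^{-1}(m_i\Z).
\]
The group $\Pi_i$ is normal in $\pi$ and acts trivially on $\cG_i$, and
$\Pi/\Pi_i$ is a finite $p$-group. So we obtain a homomorphism
\[
\vartheta_i\colon R\rtimes\Pi_i\to\cK_i,\qquad
\vartheta_i(x\gamma)=(F_i(x),\bar\gamma),
\]
where $\bar\gamma$ is the image of $\gamma$ under $\Delta\to A$. Let
$\Gamma_i:=\ker\vartheta_i$ and $\Gamma_i^\flat:=\vartheta_i^{-1}(E)$.

\begin{lem}\label{lemnormal}
Both $(\Gamma_i)$ and $(\Gamma_i^\flat)$ are normal towers in $\Gamma^*$. Their
members are torsion-free and preserve the orientation.
\end{lem}
\begin{proof}
The group $\Pi_i'=\ker(\Pi_i\to A)$ is normal in $\pi$, and $\Gamma_i$ is the
kernel of $\Gamma^*\to\cG_i\rtimes(\pi/\Pi'_i)$. For $\Gamma_i^\flat$ replace
$\cG_i$ by $\cG_i/E$. Both sequences decrease. The factor $\{\pm1\}$ records the
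orientation character, which gives the last assertion.

Since $\bigcap\Pi_i=1$, it remains to show that each non-trivial $x\in R$ survives
under some $f_{k,0}$. If $H$ and $H'$ have the same image in $\Omega_k$, then
$s_Hs_{H'}\in\Delta^{(k)}$, because $\Delta^{(k)}$ is normal in $\Gamma^*$. So two
distinct planes have distinct images for all large $k$. Write $x$ as a reduced
word $s_{H_1}\cdots s_{H_u}$. For large $k$ all levels of its letters lie in
$[-k,k]$, and $[H_1]\cdots[H_u]$ is a reduced word of length at most $k$ in $W_k$.
Hence $f_{k,0}(x)\neq1$.
\end{proof}

Put $X_i=\Gamma_i\backslash\HH^3$ and $N_i=\Pi_i\backslash\widetilde N$. As
$\vartheta_i$ need not be onto, we work with
\[
\widehat X_i:=(R\rtimes\Pi_i)\backslash(\HH^3\times\cK_i).
\]
This is a disjoint union of copies of $X_i$. The group $\cK_i$ acts on it with
quotient $N_i$, and the stabilizers have order two over the mirrors and are
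trivial elsewhere. It is triangulated by
\[
n_i:=|\cK_i|\,[\pi:\Pi_i]
\]
copies of $N$. In $N_i$ levels are defined modulo $m_i$. We write
$Y_{a,\lambda}$, $Z_{a,\lambda}$, $Z'_{a,\lambda}$ for the parts of level
$\lambda\in\Z/m_i$ of the preimages of $Y_a$, $Z_a$, $Z'_a$ in $N_i$.

\subsection{The torsion of most isotypical components}
An irreducible representation of $\cK_i$ has the form
\[
\sigma=\chi\otimes\omega\otimes\bigotimes_{k,j}\sigma_{k,j}\otimes z,
\]
where $\chi$, $\omega$, $z$ are characters of $E$, $\{\pm1\}$, $A$, and
$\sigma_{k,j}$ is an irreducible representation of $B_k$. We call a level
$\lambda\in\Z/m_i$ \emph{blank} for $\sigma$ if $\sigma_{k,j}$ is trivial whenever
$k\le i$ and $\lambda-j\in\{-k,\dots,k\}\bmod m_k$. A reflection $s_H$ of blank
level acts in $\sigma$ by the scalar $\chi(v(H))\omega(-1)$. We call $\sigma$
\emph{good} if $\chi\ne1$, $z(f)\ne0$, and some level is blank. We call it
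\emph{bad} if $\chi\neq1$ and it is not good. Both properties are Galois
invariant.

\begin{lem}\label{lembad}
The bad representations have Plancherel measure at most $2\delta$.
\end{lem}
\begin{proof}
Under the Plancherel measure the $\sigma_{k,j}$ are independent, and each is
trivial with probability $|B_k|^{-1}$. Suppose that a residue class modulo
$m_{k-1}$ satisfies the conditions for a blank level at all stages before $k$.
Among its lifts to $\Z/m_k$ there are $\lfloor m_k/((2k+1)m_{k-1})\rfloor$ whose
neighbourhoods of radius $k$ are disjoint. By \eqref{mk}, the probability that
none of them satisfies the condition at stage $k$ is at most $2^{-k}\delta$. So a
blank level exists outside a set of measure $\delta$. The set where $z(f)=0$ also
has measure at most $\delta$.
\end{proof}

For a pair $(W,W_0)$ of subcomplexes of $N_i$ and a $\cK_i$-module $V$, let
$C_*(W,W_0\,|\,V)$ be the tensor product over $\cK_i$ of $V$ with the relative
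chain complex of the preimage of $(W,W_0)$ in $\widehat X_i$. Suppose that $V$ is
a vector space over a field of characteristic different from $2$, that $A$ acts by
a character $z$, and that the reflections in the mirrors of $W$ act by scalars
$\pm1$. A simplex in a mirror with scalar $-1$ then contributes zero. Hence, if
$F$ is the union of these mirrors,
\begin{equation}\label{scalar}
C_*(W,W_0\,|\,V)\cong C_*(W,W_0\cup F;z)^{\oplus\dim V}.
\end{equation}

\begin{lem}\label{lemacyc}
Let $\sigma$ be such that $\chi\ne1$ and $z(f)\ne0$.
\begin{enumerate}
\item For all $a$ and $\lambda$, the complex
$C_*(Y_{a,\lambda},\text{entrance}\,|\,\sigma)$ is acyclic if $\omega=1$, and
$C_*(Y_{a,\lambda},\text{exit}\,|\,\sigma)$ is acyclic if $\omega\neq1$.
\item Let $\chi=\chi_a$ and let $\lambda$ be blank. Put
$(W,W')=(Z'_{a,\lambda},Z_{a,\lambda})$ if $\omega=1$, and
$(W,W')=(Z_{a,\lambda},Z'_{a,\lambda})$ otherwise. Let $W'_0$ be the union of the
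boundary components of $W'$ which are not mirrors. Then
$C_*(W,\emptyset\,|\,\sigma)$ and $C_*(W',W'_0\,|\,\sigma)$ are acyclic.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\cO\subset\C$ be the localization of $\Z[e^{2\pi i/q}]$ at a prime above $p$.
Let $\mathbb F$ be its residue field and $\bar z$ the reduction of $z$. By the
choice of $p$ we have $\bar z(f)\ne0$. The manifold $\Pi\backslash\widetilde N$ is
a component of the preimage of $N$ in $\Delta\backslash\HH^3$. So by Proposition
\ref{propgen} the preimage of each basic pair in $\Pi\backslash\widetilde N$ is
acyclic with coefficients in $\bar z$. Passing to $N_i$ amounts to tensoring the
coefficients with $\mathbb F[\Pi/\Pi_i]$. All composition factors of this module
are trivial, since $\Pi/\Pi_i$ is a $p$-group. Taking direct summands, we obtain:
\begin{quote}
$(*)$ The part of any given level of the preimage in $N_i$ of a basic pair is
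acyclic with coefficients in $\bar z$.
\end{quote}
A finite complex of finitely generated free $\cO$-modules which is acyclic over
$\mathbb F$ is acyclic. So $(*)$ also holds for $z$ over $\C$.

In (2) the reflections act by $-1$ on all mirrors of $W$ and by $+1$ on all
mirrors of $W'$. Thus (2) follows from \eqref{scalar} and $(*)$.

For (1) consider the $\cO[\cK_i]$-module
$V=\chi\otimes\omega\otimes\cO[\cL_i]\otimes z$. Since $\sigma$ is a summand of
$V\otimes\C$, it suffices to prove acyclicity for $V\otimes\mathbb F$. The
stabilizers of simplices have order at most two and $p$ is odd, so
$C_*(\,\cdot\,|\,V)$ is an exact functor of $V$. We may therefore replace
$V\otimes\mathbb F$ by its composition factors.

The group $\cL_i$ has a normal $p$-subgroup whose quotient is a product of copies
of $L$. This subgroup acts trivially on every simple module in characteristic $p$.
So the composition factors are characters
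$\chi\otimes\omega\otimes\varepsilon\otimes\bar z$, where $\varepsilon$ is a
product of characters $\eta_{k,j}$ of $L$. On the reflections of level $\lambda$,
the character $\varepsilon$ takes the value $\eta(c(H))$. Here $\eta$ is the
product of the $\eta_{k,j}$ with $\lambda-j\in\{-k,\dots,k\}\bmod m_k$, and it
does not depend on $H$. Thus such a reflection acts by $\omega(-1)$ times the sign
of its mirror in the pattern $(\chi,\eta)$. By \eqref{scalar} the complex in
question belongs to the basic pair $(Y_a,\text{entrance}\cup F_a^-)$ if
$\omega=1$, and to $(Y_a,\text{exit}\cup F_a^+)$ otherwise. It is acyclic by
$(*)$.
\end{proof}

\begin{prop}\label{propgood}
There is a constant $C_Y$, depending only on the triangulated manifold $Y$, such
that for all $\psi$, $\delta$ and $i$,
\[
\bigl|\rho\bigl(C_*(\widehat X_i;\C)^{\mathrm{good}}\bigr)\bigr|\le C_Y\,n_i .
\]
\end{prop}
\begin{proof}
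Partition the good representations according to $\chi=\chi_a$, to $\omega$, and to
the first blank level $\lambda\in\{0,\dots,m_i-1\}$. Each part $\Theta$ is Galois
stable. In particular it is closed under taking duals, so Lemma \ref{lemacyc}
applies to the $\Theta$-isotypical parts of the chain complexes.

Assume that $\omega=1$. We assemble $N_i$ by going once around the circle of
levels. Begin with $Z'_{a,\lambda}$. Add $Y_{a+1,\lambda},Y_{a+2,\lambda},\dots$,
then the collar of level $\lambda$, then $Y_{1,\lambda+1}$, and continue until only
$Z_{a,\lambda}$ is missing. Add this piece last. Each intermediate piece meets the
earlier ones exactly in its entrance, which for a collar is its initial end. The
last piece meets them in all of its boundary components other than mirrors. If
$\omega\ne1$, begin with $Z_{a,\lambda}$, go around in the opposite direction, and
end with $Z'_{a,\lambda}$.

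The preimages of these subcomplexes define a $\cK_i$-invariant filtration of
$\widehat X_i$, and hence a filtration of $C_*(\widehat X_i;\C)^\Theta$. The
quotients which belong to pieces lying over $Y$ are acyclic by Lemma
\ref{lemacyc}. A collar contains no mirrors. So its quotient is the chain complex
of a product, relative to one end, with coefficients in a unitary local system.
The inclusion of an end is a simple homotopy equivalence. Therefore this quotient
is acyclic and has $\rho=0$, however the collar is triangulated.

It follows that $\rho(C_*(\widehat X_i;\C)^\Theta)$ is the sum of the values of
$\rho$ on the quotients belonging to pieces over $Y$. Their boundary operators are
bounded in terms of the triangulation of $Y$. Together they have at most a
constant times $[\pi:\Pi_i]$ orbits of simplices, the constant being the number of
simplices of $Y$. Lemma \ref{lemint} now gives
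$|\rho(C_*(\widehat X_i;\C)^\Theta)|\le C_Yn_i\,\mu(\Theta)$. Summing over
$\Theta$ completes the proof.
\end{proof}

\section{Proof of the main results}\label{secproof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The volume of $X_i$ is a fixed multiple of $[\Gamma_0:\Gamma_i]$. The number of
loxodromic classes of $\Gamma_0$ of length at most $R$ grows at most exponentially
in $R$. So the series $\sum_{[\gamma]}\ell(\gamma)e^{-\ell(\gamma)^2/16t_0}$
converges for every $t_0$. Proposition \ref{propMP}(1), Proposition
\ref{propcusp} and Lemma \ref{lemhyp} give
$|\Tr_{\reg}(e^{-\Delta_k})|\le C\vol(X_i)$. By Proposition \ref{propMP}(2), the
integral in \eqref{split} is therefore $O(e^{-ct_0}\vol X_i)$, uniformly in $i$
and in $t_0\ge10$.

Now fix $t_0$. The two cusp terms contribute $o(\vol X_i)$ to
$\cM_{t_0}(K_{X_i})$ by Proposition \ref{propcusp}. By Lemma \ref{lemhyp} the
loxodromic term contributes at most
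\[
C(t_0)\sum_{[\gamma]}c_{\Gamma_i}(\gamma)\,\ell(\gamma)\,
e^{-\ell(\gamma)^2/16t_0}.
\]
This is $o(\vol X_i)$ by \eqref{BS} and dominated convergence. Together with the
identity term we get
\[
\limsup_{i\to\infty}\Big|\frac{\log T_{X_i}(\tau)}{\vol(X_i)}-t^{(2)}(\tau)\Big|
\le Ce^{-ct_0},
\]
and we let $t_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{korA}]
A normal tower clearly satisfies \eqref{BS}. We show that (a) implies \eqref{BS}.
If $\gamma\ne1$ has finite order, then $c_{\Gamma_i}(\gamma)=0$. The same holds for
loxodromic $\gamma$ as soon as $\ell(\Gamma_i)>\ell(\gamma)$. Let $\gamma$ be
parabolic, and choose $u$ conjugates of $\gamma$ in $\Gamma_0$ with distinct fixed
points at infinity. Any two of them generate a non-elementary group, which
contains a loxodromic element. So for large $i$ no two of them fix the same point
of $\Gamma_0/\Gamma_i$. Thus $u\,c_{\Gamma_i}(\gamma)\le[\Gamma_0:\Gamma_i]$ for
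large $i$, and $u$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
We make the choices in the following order. First choose $\nu\ge2$ with
$2^{-\nu}/(6\pi)\le\epsilon/2$. This fixes $Y$ and $C_Y$. By Lemma \ref{lemvol}
choose $\psi$ with $\vol(N)\ge2(C_Y+1)/\epsilon$, and triangulate the collar. By
Lemma \ref{lemint} there is a constant $C_N>0$, depending only on the
triangulation of $N$, such that
$|\rho(C_*(\widehat X_i;\C)^\Theta)|\le C_Nn_i\,\mu(\Theta)$ for every Galois
stable $\Theta$ and all choices in section \ref{sectower}. Finally carry out the
construction of that section with $\delta=1/(2C_N)$.

The complex $C_*(\widehat X_i;\C)$ is the orthogonal sum of its good part, its bad
part and its $E$-invariant part. By Proposition \ref{propgood} and Lemma
\ref{lembad}, the first two contribute at most $(C_Y+1)n_i$ to
$\rho(\widehat X_i)$. The group $E$ acts freely, so the third part is isometric to
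the chain complex of $\widehat X_i/E$. This manifold is a disjoint union of copies
of $\Gamma_i^\flat\backslash\HH^3$, of total volume $2^{-\nu}n_i\vol(N)$. By Lemma
\ref{lemnormal} we may apply Lemma \ref{lemtower}(3) to the tower
$(\Gamma_i^\flat)$. We obtain
\[
\limsup_{i\to\infty}\frac{\rho(X_i)}{\vol(X_i)}
=\limsup_{i\to\infty}\frac{\rho(\widehat X_i)}{n_i\vol(N)}
\le\frac{2^{-\nu}}{6\pi}+\frac{C_Y+1}{\vol(N)}\le\epsilon .
\]

Put $\Gamma_0:=\Gamma_1$. By Lemma \ref{lemnormal},
$X_0=\Gamma_0\backslash\HH^3$ is a closed oriented hyperbolic manifold and
$(\Gamma_i)$ is a normal tower in $\Gamma_0$. Lemma \ref{lemtower}(2) gives the
bound for the torsion in homology. It also shows that
$\liminf_i\rho(X_i)/\vol(X_i)\ge0$. The bound for $|\log T_{X_i}(1)|$ now follows
from Lemma \ref{lemtower}(1).
\end{proof}

\begin{thebibliography}{ABB}
\bibitem[ABB]{ABB} M. Abert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov,
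J. Raimbault, I. Samet, \emph{On the growth of $L^2$-invariants for sequences of
lattices in Lie groups}, Ann. of Math. 185 (2017).
\bibitem[Ad]{Ad} C. Adams, \emph{Volumes of $n$-cusped hyperbolic $3$-manifolds},
J. London Math. Soc. 38 (1988).
\bibitem[Ag1]{Ag1} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1
(2008).
\bibitem[Ag2]{Ag2} I. Agol, \emph{The virtual Haken conjecture}, with an appendix
by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
\bibitem[BV]{BV} N. Bergeron, A. Venkatesh, \emph{The asymptotic growth of torsion
homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).
\bibitem[Be]{Be} T. Berland, \emph{Asymptotic behaviour of analytic torsion and
cohomological torsion for $\Q$-rank $1$ arithmetic groups}, arXiv:2604.22711.
\bibitem[BD]{BD} J. Brock, N. Dunfield, \emph{Injectivity radii of hyperbolic
integer homology $3$-spheres}, Geom. Topol. 19 (2015).
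\bibitem[DS]{DS} W. Dicks, T. Schick, \emph{The spectral measure of certain
elements of the complex group ring of a wreath product}, Geom. Dedicata 93 (2002).
\bibitem[DK]{DK} G. Duchamp, D. Krob, \emph{The lower central series of the free
partially commutative group}, Semigroup Forum 45 (1992).
\bibitem[FK]{FK} S. Friedl, T. Kim, \emph{Taut sutured manifolds and twisted
homology}, Math. Res. Lett. 20 (2013).
\bibitem[FV]{FV} S. Friedl, S. Vidussi, \emph{The Thurston norm and twisted
Alexander polynomials}, J. Reine Angew. Math. 707 (2015).
\bibitem[Ga]{Ga} D. Gabai, \emph{Foliations and the topology of $3$-manifolds},
J. Differential Geom. 18 (1983).
\bibitem[Gu]{Gu} Q. Guo, \emph{Cofinal towers of hyperbolic link complements with
vanishing homology torsion}, arXiv:2608.06601.
\bibitem[HW]{HW} F. Haglund, D. Wise, \emph{Special cube complexes}, Geom. Funct.
Anal. 17 (2008).
\bibitem[Ka]{Ka} H. Kammeyer, \emph{A counterexample to the determinant
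approximation conjecture}, arXiv:2609.15567.
\bibitem[Le]{Le} T. L\^e, \emph{Growth of homology torsion in finite coverings and
hyperbolic volume}, Ann. Inst. Fourier 68 (2018).
\bibitem[Lu1]{Lu1} W. L\"uck, \emph{$L^2$-invariants: theory and applications to
geometry and $K$-theory}, Springer, 2002.
\bibitem[Lu2]{Lu2} W. L\"uck, \emph{Approximating $L^2$-invariants and homology
growth}, Geom. Funct. Anal. 23 (2013).
\bibitem[Lu3]{Lu3} W. L\"uck, \emph{Approximating $L^2$-invariants by their
classical counterparts}, EMS Surv. Math. Sci. 3 (2016).
\bibitem[Ly1]{Ly1} R. Lyons, \emph{Asymptotic enumeration of spanning trees},
Combin. Probab. Comput. 14 (2005).
\bibitem[Ly2]{Ly2} R. Lyons, \emph{Identities and inequalities for tree entropy},
Combin. Probab. Comput. 19 (2010).
\bibitem[MM]{MM} J. Matz, W. M\"uller, \emph{Analytic torsion for arithmetic
locally symmetric manifolds and approximation of $L^2$-torsion}, arXiv:2002.04598.
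\bibitem[Mc]{Mc} C. McMullen, \emph{The Alexander polynomial of a $3$-manifold and
the Thurston norm on cohomology}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).
\bibitem[MP]{MP} W. M\"uller, J. Pfaff, \emph{The analytic torsion and its
asymptotic behaviour for sequences of hyperbolic manifolds of finite volume},
J. Funct. Anal. 267 (2014); numbering as in arXiv:1307.4914.
\bibitem[My]{My} R. Myers, \emph{Excellent $1$-manifolds in compact
$3$-manifolds}, Topology Appl. 49 (1993).
\bibitem[Ra]{Ra1} J. Raimbault, \emph{Asymptotics of analytic torsion for
hyperbolic three-manifolds}, arXiv:1212.3161.
\bibitem[Tu]{Tu} V. Turaev, \emph{Introduction to combinatorial torsions},
Birkh\"auser, 2001.
\end{thebibliography}

\end{document}
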